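\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\parskip \medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ed}{\operatorname{end}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Brownian paths\\ in the $3d$ double-dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two independent uniform dimer covers of $\Z^d$, $d>2$, form finite loops and bi-infinite self-avoiding paths. We prove that the infinite paths are diffusive: their finite-dimensional distributions converge to those of Brownian motion. The dimer measure is any limit of the monomer-dimer model at vanishing monomer activity. Our second result concerns a small positive activity $\lambda$. The paths which join monomers converge to Brownian motion killed at an exponential time, and the monomer correlation takes the Debye--H\"uckel form, with a screening length asymptotic to a constant times $\lambda^{-1/2}$. Both results hold in every dimension $d>2$.
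\end{abstract}

\section{Introduction}
In the plane, the loops of the double-dimer model have a conformally invariant scaling limit \cite{Kenyon,Dubedat}, and convergence of the curves to $\mathrm{CLE}_4$ has recently been obtained in the half-plane \cite{OpenAI}. In higher dimension the model is not solvable. Monomer correlations are known to have long-range order (see \cite{SS} for $d\ge4$ and \cite{T} for $d\geq3$), and Quitmann and Taggi \cite{QT} deduced that the loops are macroscopic. Klippel, Taggi and Wu \cite{KTW} extended these results to general weights, and the large deviations of the flow were determined in \cite{CSW}. These works leave open what a long loop looks like. Physicists predict that the model is in a Coulomb phase \cite{HKMS}, and that long loops in such phases are Brownian \cite{JHM,Nahum}.

Our first theorem proves this prediction in the sense of finite-dimensional distributions. The paths are strictly self-avoiding and the model has no small parameter. In three dimensions a Brownian path meets itself at every scale, and a single self-avoiding walk is not believed to be Brownian. The theorem thus says that the other loops screen the self-repulsion completely. For comparison, the Brownian limit of the self-avoiding walk \cite{HS} and the diffusive analysis of the interchange process in \cite{ES} require $d\ge5$. For the monomer double-dimer model at large monomer activity, a forced walk becomes a straight line \cite{BT}.

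Our second theorem concerns two independent monomer-dimer configurations. Correlations in this model decay exponentially at every positive activity \cite{HL,vdB,Q}, and the dependence of the decay on the activity is raised as an open problem in \cite{Q,TW}. We find the scaling limit of the open paths and of the monomer correlation as the activity tends to zero.

The argument builds on the recursion and the path identity of Heilmann and Lieb \cite{HL}, read as a walk on Godsil's tree of paths \cite{Godsil}. Long-range order is taken from \cite{T}. We reconnect paths in the spirit of \cite{KRS} and of cluster swapping \cite{Sheffield}. Our a priori bounds use a commutator estimate of Bogoliubov type for the transfer matrix \cite{Lieb}; a different inequality of this type for dimers is in \cite{TW}.

\section{Definitions and results}
Write $G=\Z^d$, let $o$ be the origin, and let $\eps(x)=1$ for even and $\eps(x)=-1$ for odd vertices. The monomer-dimer model with activity $\lambda>0$ gives a matching of a finite graph the weight $\lambda^{\#\text{monomers}}$, where a monomer is an uncovered vertex. It has a unique infinite-volume limit $\mu_\lambda$ on $G$, which has all the symmetries of the lattice \cite{HL,vdB}. We denote its monomer density by $\lambda M(\lambda)$.

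Given two matchings, colour the first blue and the second red. Direct blue edges from even to odd and red edges from odd to even. The components of the superposition are then directed loops, directed paths and isolated vertices. A doubled edge counts as a loop. We let $Y_n$ be the vertex reached from $o$ after $n$ steps along the arrows, and $B$ a standard Brownian motion in $\R^d$.

\paragraph{The double-dimer model.}
Let $\mu$ be any weak limit point of $\mu_\lambda$ as $\lambda\downarrow0$. It is a translation invariant measure on dimer covers of $G$, and it is uniform in each finite region given the configuration outside. Put $\P=\mu\otimes\mu$, and let $\mathcal I$ be the event that $o$ lies on a bi-infinite path.

\begin{theorem}\label{thm1}
Suppose that $d>2$. There exist $M_0,\sigma\in(0,\infty)$, depending only on $d$, such that $\P(\mathcal I)=2dM_0^2$ and, under $\P(\,\cdot\mid\mathcal I)$,
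\[
\Big(\frac{Y_{\lfloor nt\rfloor}}{\sqrt n}\Big)_{t\ge0}\longrightarrow(\sigma B_t)_{t\ge0}\qquad\text{as }n\to\infty,
\]
in the sense of finite-dimensional distributions.
\end{theorem}

We do not prove tightness in the uniform norm, that is, we do not exclude rare fast excursions which return to their starting point. Nor do we prove that $\mu$ is also the local limit of the uniform measures on tori.

\paragraph{The double monomer-dimer model.}
Under $\P_\lambda=\mu_\lambda\otimes\mu_\lambda$ all components are finite. A path component with at least one edge is called an \emph{open path}, and its vertices are called \emph{open}. Let $m_x$ be the indicator of a monomer at $x$.

\begin{theorem}\label{thm2}
Suppose that $d>2$, and let $\lambda\downarrow0$. With the constants of Theorem~\ref{thm1}, $M(\lambda)\to M_0$ and $\P_\lambda(o\text{ is open})\to2dM_0^2$. Given that $o$ is open, the process $(\sqrt\lambda\,Y_{\lfloor t/\lambda\rfloor})_{t\geq0}$, killed when the path ends, converges in finite-dimensional distributions to $\sigma B$ killed at an independent exponential time of mean $2dM_0$. Moreover, for every $k\in\R^d$,
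\begin{equation}\label{debye}
\frac1{\lambda M(\lambda)}\sum_{x\ne o}\big|\mathrm{Cov}_{\mu_\lambda}(m_o,m_x)\big|\,e^{i\sqrt\lambda\,k\cdot x}\longrightarrow\frac1{1+dM_0\sigma^2|k|^2}.
\end{equation}
\end{theorem}

The screening length is therefore asymptotic to $\sigma\sqrt{dM_0/\lambda}$. It is determined by the density and the diffusivity of the infinite double-dimer paths.

\section{Proof of the theorems}
We read an open path as a random walk in the graph from which its own past has been removed. The main step, Proposition~\ref{forget}, is that the best prediction of its end-point depends asymptotically only on its present position. Three facts are used. The prediction is a martingale, so it hardly changes along a path. Nearby paths can be reconnected, so it hardly changes in space. Finally, it is insensitive to paths which start far away. Together these facts force it to be deterministic.

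The errors are summable over scales, which lets us differentiate in $\theta=\log\lambda$. We find that raising the activity amounts to killing the path at a constant rate. This identifies the limit in Theorem~\ref{thm2}, and Theorem~\ref{thm1} follows by comparing the activities $0$ and $\lambda$ over times much shorter than $1/\lambda$.

Throughout, $d>2$, $\lambda$ is small, and $c,C>0$ are constants which do not depend on $\lambda$. We write $O(\delta)$ for a quantity which, for \emph{every} $K$, is at most $C_K(\log(1/\lambda))^{-K}$ in absolute value.

\subsection{The monomer-dimer walk}
Let $H$ be a finite subgraph of $G$ or of an even torus, with vertex activities $\lambda_v$, equal to $\lambda$ unless stated otherwise. Let $Z(H)$ be its partition function, and set
\[
z_H(S)=Z(H-S)/Z(H),\qquad h_H(x)=z_H(\{x\}).
\]
By $z_H(S,S',\dots)$ we mean $z_H$ of the union if the sets are disjoint, and zero otherwise. Paths are self-avoiding, and inside $z_H$ they stand for their vertex sets. A \emph{ray} from $x$ is a finite path starting at $x$, possibly with no edges.

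Distinguishing how $x$ is covered gives
\begin{equation}\label{rec}
1/h_H(x)=\lambda_x+\sum_{y\sim x}h_{H-x}(y).
\end{equation}
This defines a walk $X_0=x,X_1,\dots,X_N$. It stops at $x$ with probability $\lambda_xh_H(x)$. It moves to $y$ with probability $h_H(x)h_{H-x}(y)$, and then continues in $H-x$. Its law on rays is
\[
P^H_x(\gamma)=\lambda_{\ed\gamma}\,z_H(\gamma)^2/h_H(x).
\]
Put $s=\sum_yh_{H-x}(y)$. The probability of stopping within one step is at least $\lambda(1+s^2/2d)/(\lambda+s)\ge c\lambda$. Hence, uniformly in $H$,
\begin{equation}\label{tail}
P_x^H(N\ge n)\le Ce^{-c\lambda n}.
\end{equation}
For fixed $\lambda$ the sums over paths below therefore converge uniformly in $H$, and all statements extend to $H=G-S$ with $S$ finite. We omit $H$ when $H=G$. Thus $h(x)=M:=M(\lambda)$. We also write $P=P_\lambda$ for $P_o$, and $E$ for its expectation.

If all activities have positive real part, induction in \eqref{rec} shows that $Z(H)\neq0$ and
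\begin{equation}\label{ward}
\Re h_H(x)=\sum_{\gamma\text{ ray from }x}|z_H(\gamma)|^2\Re\lambda_{\ed\gamma}>0.
\end{equation}
Given $f:G\to[-1,1]$, a subscript $t$ refers to the activities $\lambda e^{-t\eps(v)f(v)}$. These have positive real part for $|t|<\pi/2$, so the Schwarz lemma gives
\begin{equation}\label{schwarz}
\big|\log\big(h_{H,t}(x)/h_H(x)\big)\big|\le C\qquad\text{for complex }|t|\le1.
\end{equation}
Differentiating \eqref{rec}, we obtain a formula for the \emph{prediction}
\begin{equation}\label{psi}
\Psi_H(x):=E_x^Hf(X_N)=\eps(x)\,\partial_t\log h_{H,t}(x)\big|_{t=0}.
\end{equation}
We extend $\Psi$ linearly to complex $f$.

\paragraph{Switching.}
Superimpose matchings of $H-A$ and $H-A'$, where $A\cap A'=\emptyset$. The components which meet $A\cup A'$ are rays ending at monomers, and \emph{connections} between two points of $A\cup A'$. A connection joins points of opposite parity in the same set, or points of equal parity in different sets. The colours on these components are forced, and the rest is an arbitrary pair of matchings. Summing over all such systems $\Gamma$ of disjoint paths,
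\begin{equation}\label{switch}
z_H(A)z_H(A')=\sum_\Gamma\omega_H(\Gamma),\qquad\omega_H(\Gamma):=\lambda^{\#\text{rays}}z_H(\Gamma)^2.
\end{equation}
In general each ray carries the activity of its end-point, in the matching for which that point is a monomer. Comparing the two ways of distributing two points gives the identity of Heilmann and Lieb,
\begin{equation}\label{HL}
z_H(x,y)-h_H(x)h_H(y)=-\eps(x)\eps(y)W_H(x,y),\qquad W_H(x,y):=\sum_{\gamma:x\to y}z_H(\gamma)^2.
\end{equation}
It also holds for $x=y$. After multiplication by $Z(H)^2$ it is a polynomial identity in the activities. Note that $\sum_y\lambda_yW_H(x,y)=h_H(x)$.

By \eqref{switch} and \eqref{HL}, the pairs of disjoint rays $R,R'$ from $x\neq y$ have total weight at most $h_H(x)h_H(y)$, with equality for opposite parities. In the latter case, use the parameter $t$ in one matching and $-t$ in the other, and differentiate at $t=0$. Only the end-points contribute, and we get
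\begin{equation}\label{pair}
\sum_{R,R'}\omega_H(R,R')\big(f(\ed R)+f(\ed R')\big)=h_H(x)h_H(y)\big(\Psi_H(x)+\Psi_H(y)\big).
\end{equation}

The influence of a path $\gamma$ on a vertex $y$ is measured by $I_y(\gamma)=z_H(\gamma,y)/(z_H(\gamma)h_H(y))$, which vanishes if $y\in\gamma$.

\begin{lemma}\label{three}
For all positive activities and all $x,y,v\in H$,
\[
\sum_{\gamma:x\to v}z_H(\gamma)^2\big(1-I_y(\gamma)\big)^2=\frac{W_H(x,y)W_H(y,v)}{h_H(y)^2}.
\]
\end{lemma}
\begin{proof}
For $y\in\{x,v\}$ this is immediate. Otherwise replace $\lambda_y$ by $\lambda_y-1/h_H(y)$ in the polynomial form of \eqref{HL} for $x,v$. This turns $Z(H)$ into zero and multiplies $Z(H-\gamma)$ by $1-I_y(\gamma)$. By \eqref{HL}, it turns $Z(H-x)$ into $\eps(x)\eps(y)Z(H)W_H(x,y)/h_H(y)$, and similarly for $v$.
\end{proof}

\paragraph{Marked paths.}
A directed path $\gamma$ with at least one edge is an open path under $\P_\lambda$ with probability $\lambda^2z(\gamma)^2$. Removing a given edge of $\gamma$ leaves two rays from adjacent vertices, and such pairs have total weight $M^2$. Consequently
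\[
\P_\lambda(o\text{ is open})=2dM^2+O(\lambda),\qquad\tau:=EN=2dM/\lambda.
\]
Define a probability measure on marked paths by $Q(\gamma,n)=Q_\lambda(\gamma,n)=P(\gamma)/\tau$ for $1\le n\le N$. Up to translation, this is the law of the open path through a given vertex, marked at that vertex, given that the vertex is open and is not the first of its path. Moving the mark by $j$ steps, when this is possible, gives a measure dominated by $Q$. The mark is within $j$ steps of an end with probability at most $2j/\tau+O(\lambda)$. Reversing the path changes $Q$ by $O(\lambda)$ in total variation.

\paragraph{A priori bounds.}
The next proposition is proved in the appendix.

\begin{proposition}\label{apriori}
We have $c\le M\le1$, $E|X_N|^2\le C/\lambda$, and
\[
\Big|\sum_yW(o,y)e^{ik\cdot y}\Big|\le\frac{C}{\sum_i\sin^2k_i}.
\]
\end{proposition}

The last sum is also at most $M/\lambda$. Fourier inversion, comparison with a Fej\'er kernel, and Parseval's identity give, respectively,
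\begin{equation}\label{W}
W\le C,\qquad\sum_{|y|\le r}W(o,y)\le Cr^2\quad(r\geq1),\qquad\sum_yW(o,y)^2\le C\lambda^{-1/2}.
\end{equation}
In Lemma~\ref{three} keep only the paths through $y$, and sum over $y$. With $|\gamma|$ the number of vertices, this yields
\begin{equation}\label{long}
\sum_{\gamma:x\to v}|\gamma|\,z(\gamma)^2\le C\lambda^{-1/2}.
\end{equation}
A directed loop $\gamma$ is present with probability $z(\gamma)^2$. Thus a given vertex lies on a loop with at least $n$ vertices with probability at most $C\lambda^{-1/2}/n$.

Define the centred correlations $A(U)$ by $z(S)=M^{|S|}\sum_{U\subset S}A(U)$ for all finite $S$. The following estimate is of Sz\'asz type; compare \cite{BB}.

\begin{lemma}\label{szasz}
If $W(x,y)\le\eta$ for all distinct $x,y\in U$, then $|A(U)|\le(|U|\eta/M^2)^{|U|/2}$. In particular, $z(S)$ is bounded by a constant depending only on $|S|$ and $d$.
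\end{lemma}
\begin{proof}
Let $p(t)=\sum_{V\subset U}A(V)\prod_{y\in V}(\eps(y)t)$. This is $\prod_{y\in U}(1-\eps(y)t)$ times the infinite-volume limit of $Z'/Z$, where in $Z'$ the activity of each $y\in U$ is increased by $\eps(y)t/(M(1-\eps(y)t))$. For $\operatorname{Im}t>0$ the even activities have arguments in $[0,\pi)$ and the odd ones in $(-\pi,0]$. Multiplying them by $e^{-i\alpha}$ and $e^{i\alpha}$ respectively changes $Z'$ by a phase. For $\alpha$ just below $\pi/2$ it makes all real parts positive. So $Z'\ne0$, and by Hurwitz's theorem $p$ has only real zeros.

Write $p(t)=\prod_{i=1}^{|U|}(1+a_it)$. Then $\sum a_i=0$, and \eqref{HL} gives $\sum a_i^2\le|U|^2\eta/M^2$. Since $|A(U)|=\prod|a_i|$, the inequality of arithmetic and geometric means finishes the proof.
\end{proof}

\begin{lemma}\label{ac}
Consider the systems $\Gamma$ formed by a bounded number of disjoint rays from prescribed vertices and connections between prescribed pairs.
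\begin{enumerate}
\item[(a)] For $S$ of bounded size, $\sum_\Gamma\lambda^{\#\mathrm{rays}}z(\Gamma,S)^2\le C$.
\item[(b)] If a set of systems has total weight $\eta$, then the systems obtained from them by adding a disjoint ray from a given vertex have total weight at most $C\sqrt\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a ray $R$ from $x$ and a connection $\gamma$ from $x$ to $v$,
\[
\sum_R\lambda z(T,R)^2=z(T)z(T,x),\qquad\sum_\gamma z(T,\gamma)^2\le z(T)z(T,x,v)+z(T,x)z(T,v).
\]
Part (a) follows by induction on the number of paths, starting from Lemma~\ref{szasz}. Part (b) follows from the first formula, the Cauchy--Schwarz inequality and (a).
\end{proof}

\subsection{Distant rays do not affect the prediction}

\begin{lemma}\label{decouple}
Let $|f|\le1$ and $x\ne y$. Summing over rays $R$ from $x$ and $R'$ from $y$,
\[
\sum_{R,R'}\omega_H(R,R')\,|\Psi_{H-R}(y)-\Psi_H(y)|\le C\big(h_H(x)h_H(y)\big)^{11/12}W_H(x,y)^{1/12}.
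\]
\end{lemma}
\begin{proof}
We may take $H$ finite and $f$ real. In this proof we drop the subscript $H$. Put $g=W(x,y)/(h(x)h(y))$. The claim is trivial for $g>1$, so let $g\le1$.

\emph{Step 1: $W_t(x,y)\le Ch(x)h(y)g^{1/3}$ for real $|t|\le1/2$.}
Add $s=1/h(y)$ to the activity at $y$. For $\gamma\ni y$ this divides $z_t(\gamma)$ by $1+sh_t(y)$. At $t=0$ it changes $h(x)$ by a factor at most $1+g$. The bound \eqref{schwarz} also holds for these activities, so \eqref{ward} gives
\[
\sum_{\gamma:x\to y}|z_t(\gamma)|^2\le Ch(x)h(y)\qquad\text{for complex }|t|\le1.
\]
Each $\log|z_t(\gamma)|$ is harmonic in $t$. The Poisson kernel of the unit disc at a point $|t|\le1/2$ is at least one third of that at $0$. Hence, for a probability measure $\nu$ on the circle which depends only on $t$,
\[
|z_t(\gamma)|^2\le z(\gamma)^{2/3}\Big(\int|z_u(\gamma)|^2\,d\nu(u)\Big)^{2/3}.
\]
Summing over $\gamma$ with H\"older's inequality proves Step 1.

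\emph{Step 2.}
Consider the vectors $\alpha_t(R)=z_t(R)$ and $\beta_t(R)=z_t(R,y)/h_t(y)$, indexed by rays from $x$, with the norm $\|v\|^2=\lambda\sum_R|v(R)|^2/h(x)$. By \eqref{ward} and \eqref{schwarz}, in $H$ and in $H-y$, both have norm at most $C$ for $|t|\le1$. Sum Lemma~\ref{three} over $v$ with weight $\lambda_v$. By Step 1 this gives $\|\alpha_t-\beta_t\|\le Cg^{1/6}$ for $0\le t\le1/2$. Cauchy's estimates and Taylor's formula at $t=g^{1/12}/2$ then give $\|\alpha_0'-\beta_0'\|\le Cg^{1/12}$.

Now $\beta=\alpha I_y$, so $\alpha'-\beta'=\alpha'(1-I_y)-\alpha I_y'$. By Cauchy--Schwarz,
\[
E_x|I_y'|\le\|\alpha_0\|\,\|\alpha_0'-\beta_0'\|+\|\alpha_0'\|\,\|\alpha_0-\beta_0\|\le Cg^{1/12}.
\]
By \eqref{psi}, $|I_y'(R)|=I_y(R)|\Psi_{H-R}(y)-\Psi_H(y)|$. Since $\sum_{R'}\omega(R,R')=h(x)h(y)P_x(R)I_y(R)$, the lemma follows.
\end{proof}

\begin{corollary}\label{several}
Consider the systems of four disjoint rays from given vertices, including $R$ from $x$ and $R'$ from $y$. Let $\Gamma$ consist of a fixed selection of the other two rays. Then
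\[
\sum\omega\,|\Psi_{G-\Gamma-R}(y)-\Psi_{G-\Gamma}(y)|\le CW(x,y)^c.
\]
\end{corollary}
\begin{proof}
First omit the rays outside $\Gamma,R,R'$. Apply Lemma~\ref{decouple} in $G-\Gamma$ and sum over $\Gamma$ with H\"older's inequality. One factor is a power of $\sum\lambda^{\#\Gamma}z(\Gamma,x)z(\Gamma,y)$, which is bounded by Lemma~\ref{ac}(a). The other is a power of the total weight of $\Gamma$ together with a connection from $x$ to $y$. This weight is at most $CW(x,y)^{1/4}$ by Lemma~\ref{ac}(b). To restore the omitted rays, use Markov's inequality, Lemma~\ref{ac}(b) and $|\Psi|\le1$.
\end{proof}

From now on $f(x)=e^{ik\cdot x}$, which includes $f=\eps$. Translating a path then multiplies all predictions by the same phase. Set
\[
m=2\lceil\lambda^{-3/4}\rceil,\qquad J=\lceil\lambda^{-7/8}\rceil,\qquad a=1/100.
\]
For a path $(X_0,\dots,X_N)$ define
\[
\Psi_n=\Psi_{G-\{X_0,\dots,X_{n-1}\}}(X_n),\qquad\Psi_n^+=\Psi_{G-\{X_n,\dots,X_{n+m-1}\}}(X_{n+m}).
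\]
The first depends only on the path up to time $n$, and the second only on the next $m$ steps. Call the path \emph{regular} at $X_n$ if
\[
J\le n\le N-J,\qquad\max_{|j-n|\le J}|\Psi_j-\Psi_n|\le\lambda^a,\qquad|\Psi_n^+-\Psi_n|\le2\lambda^a.
\]

\begin{lemma}\label{regular}
Under $Q$, the path is regular at the mark with probability $1-O(\lambda^c)$.
\end{lemma}
\begin{proof}
The first condition fails with probability $O(\lambda J)$. Put $\Psi_n=f(X_N)$ for $n>N$. Then $\Psi$ is a bounded martingale under $P$. Doob's inequality and orthogonality of increments give $\sum_nE\max_{|j-n|\le J}|\Psi_j-\Psi_n|^2\le CJ$. So the second condition fails with probability $O(J\lambda^{1-2a})$.

It remains to compare $\Psi_n^+$ with $\Psi_{n+m}$. Translate $X_n$ to $o$, and put $T=\{X_n,\dots,X_{n+m-1}\}$, $x=X_{n-1}$ and $y=X_{n+m}$. The rest of the path consists of rays from $x$ and $y$ in $G-T$. Lemma~\ref{decouple} and H\"older's inequality give
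\[
Q\big[|\Psi_{n+m}-\Psi_n^+|;\,n+m\le N\big]\le C\Big(\sum z(T)^2h_{G-T}(x)h_{G-T}(y)\Big)^{\frac{11}{12}}\Big(\sum z(T)^2W_{G-T}(x,y)\Big)^{\frac1{12}}.
\]
As $x$ and $y$ have opposite parity, the first sum is the weight of the marked paths in question, and so is at most $2dM^2$. The second is a sum of $z(\gamma)^2$ over paths from $o$ to a neighbour of $o$ with at least $m$ vertices. By \eqref{long} it is $O(\lambda^{1/4})$. The right side is thus $O(\lambda^{1/48})$, and Markov's inequality completes the proof.
\end{proof}

\subsection{Open paths are everywhere}

\begin{lemma}\label{everywhere}
Let $p_\rho$ be the $\P_\lambda$-probability that no even vertex within distance $\rho$ of $o$ is open. For every $K$ we have $p_\rho\le C_K\rho^{-K}$, uniformly in $\lambda$.
\end{lemma}
\begin{proof}
Let $\rho$ be large and $n=\lfloor\rho^{1/10}\rfloor$. By \eqref{W} and a random choice, the ball contains edges $b_iw_i$, $1\le i\le n$, with $b_i$ even, such that $W\le\eta:=Cn^{-8}$ between end-points of different edges. They are disjoint, because $W(x,x)=M^2$. For an open path $\gamma$, let $N_\gamma$ be the number of these edges which are blue edges of $\gamma$.

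For $S\subset\{1,\dots,n\}$ write $b_S=\{b_i:i\in S\}$ and $w_S=\{w_i:i\in S\}$. By \eqref{switch}, $z(b_S)z(w_S)$ is the probability that the edges indexed by $S$ are blue and lie on distinct open paths. Therefore, with $s=K(\log n)/n$ and $u=sM^2$,
\begin{align*}
\E_\lambda\prod_\gamma(1-sN_\gamma)&=\sum_S(-s)^{|S|}z(b_S)z(w_S)\\
&=\sum_{U,V}A(b_U)A(w_V)(-u)^{|U\cup V|}(1-u)^{n-|U\cup V|}.
\end{align*}
Lemma~\ref{szasz} gives $\sum_U|A(b_U)|\le\sum_jn^j(Cn\eta)^{j/2}\le2$, and likewise for $w$. So the expectation is at most $4n^{-KM^2}$.

Next fix $j$, and suppose that $N_\gamma\ge j+2$ for some $\gamma$. Then $\gamma$ consists of two rays and a connection between end-points $x,v$ of two of our edges. This connection contains $b_U$ for a set $U$ of $j$ further indices. Lower the activities on $b_U$ by $1/M$ and use the polynomial form of \eqref{HL}. The terms of the connections containing $b_U$ do not change, and the other terms are nonnegative. Hence these connections have total weight at most
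\[
|\tilde z(\{x,v\})\tilde z(\emptyset)-\tilde z(\{x\})\tilde z(\{v\})|,\qquad\text{where }\tilde z(S)=M^{|S|}\sum_{S'\subset S}A(b_U\cup S').
\]
By Lemma~\ref{szasz} this is at most $C_j\eta^j$. Adding the two rays by Lemma~\ref{ac}(b) and summing over the choices of edges,
\[
\P_\lambda(N_\gamma\ge j+2\text{ for some }\gamma)\le C_jn^{j+2}\eta^{j/4}\le C_jn^{2-j}.
\]
Outside this event the product $\prod_\gamma(1-sN_\gamma)$ is nonnegative for large $n$. It is always at least $-e^{sn}=-n^K$, and it equals one on the event defining $p_\rho$. Thus $p_\rho\le4n^{-KM^2}+C_jn^{K+2-j}$. Since $M\ge c$, it suffices to choose $K$ and then $j$ large.
\end{proof}

\subsection{The walk forgets its past}
If $x$ is the $n$-th vertex of an open path, let $\Lambda(x)$ be the value of $\Psi_n$ for that path.

\begin{lemma}\label{labels}
Fix $K_0$, and let $|x-y|_1\le r\le(\log(1/\lambda))^{K_0}$. Then
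\[
\P_\lambda\big(x,y\text{ are open and }|\Lambda(x)-\Lambda(y)|>\lambda^{a/2}\big)=O(\delta).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: reconnection.}
Call a lattice path $b_0,w_1,b_1,\dots,b_{j-1},w_j$, with $b_0$ even, a \emph{bridge} if $b_0$ and $w_j$ are open, its other vertices lie on loops, and the edges $w_ib_i$ are blue. Fix a lattice path with $j\le\log(1/\lambda)$. We claim that it is a bridge with $|\Lambda(b_0)-\Lambda(w_j)|>5\lambda^a$ with probability $O(\lambda^c)$.

At a cost $O(\lambda^c)$ we may assume the following.
\begin{itemize}
\item The open paths through $b_0$ and $w_j$ are regular at these vertices, by Lemma~\ref{regular}.
\item The loops meeting the bridge have fewer than $J$ vertices in total, by \eqref{long}.
\item The vertices $b_0,w_j$ are not more than $J$ steps apart on a single open path. Such a path consists of a long connection and at most two rays, so \eqref{long} and Lemma~\ref{ac}(b) apply.
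\end{itemize}
If $b_0,w_j$ are on the same open path, regularity gives the claim. Otherwise let $u,u'$ be their blue partners. Remove the blue edges $b_0u$, $w_ju'$ and $w_ib_i$, and add the blue edges $b_{i-1}w_i$. For fixed $u,u'$ this map is injective and preserves weights, and the new blue configuration is a matching of $G-\{u,u'\}$.

Let $\gamma'$ be the new component of $b_0$. It follows the old past of $b_0$ and then enters the vertex set of the loops. It can leave that set only through $b_{j-1}w_j$, so it reaches $w_j$ within $J$ steps. It then follows the old future of $w_j$. (For $j=1$ it steps directly to $w_1$.) In particular $\gamma'$ has the old value of $\Psi$ at $b_0$ and the old value of $\Psi^+$ at $w_j$. If it is regular at both vertices, then $|\Lambda(b_0)-\Lambda(w_j)|\le5\lambda^a$.

The remaining configurations have probability at most
\[
\sum_{u,u'}\ \sum_{\gamma'\text{ irregular at }b_0\text{ or }w_j}\lambda^2z(\gamma')\,z(\gamma',u,u').
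\]
This is $O(\lambda^c)$ by Cauchy--Schwarz, Lemma~\ref{regular} and Lemma~\ref{ac}(a), which proves the claim.

Now set $\ell=\lfloor c_0\log(1/\lambda)\rfloor$ with $c_0$ small. By a union bound, with probability $1-O(\lambda^c)$, every bridge with $j\le2\ell+1$ which starts within distance $r+2\ell$ of $x$ has $|\Lambda(b_0)-\Lambda(w_j)|\le5\lambda^a$.

\emph{Step 2: there are many bridges.}
Let $S_i$ be the set of end-points $b_j$ of paths $b_0,w_1,b_1,\dots,w_j,b_j$ with $0\le j\le i$, where $b_0$ is even and open, the other vertices lie on loops, and the edges $w_1b_1,\dots,w_jb_j$ are blue. Define a set $S_i'$ of odd vertices by exchanging the parities. Both sets have the same density $1-u_i$ in their sublattice.

If an odd vertex has a neighbour in $S_i$, then it is a blue monomer or its blue partner is in $S_{i+1}$. Let $q_i$ be the probability that a given odd vertex has neighbours both in and outside $S_i$. Counting its neighbours, we see that it has one in $S_i$ with probability at least $1-u_i+q_i/2d$. Translation invariance gives
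\[
u_i-u_{i+1}\ge q_i/2d-\lambda.
\]
On the other hand $u_i\le p_\rho+C\rho^dq_i$, because $S_i$ contains all open even vertices. Iterating,
\[
u_\ell\le e^{-c\ell\rho^{-d}}+p_\rho+C\rho^d\lambda.
\]
With $\rho=\ell^{1/(2d)}$, Lemma~\ref{everywhere} gives $u_\ell=O(\delta)$.

\emph{Step 3.}
Extend $\Lambda$ to $S_\ell\cup S'_\ell$ by giving each non-open vertex the value at the start of one of its defining paths. For adjacent $b\in S_\ell$ and $w\in S_\ell'$, concatenate the path of $b$, the edge $bw$ and the reversed path of $w$. Erasing cycles leaves a bridge with $j\le2\ell+1$. On the event of Step 1, the extended values at such neighbours near $x$ differ by at most $5\lambda^a$. A fixed shortest path from $x$ to $y$ lies in $S_\ell\cup S'_\ell$ with probability at least $1-(r+1)u_\ell$. The lemma follows.
\end{proof}

Let $\varphi_\lambda(k)=Ee^{ik\cdot X_N}$, which is real by symmetry.

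\begin{proposition}\label{forget}
For $f(x)=e^{ik\cdot x}$ we have, uniformly in $|k|\le\lambda^{1/4}$,
\[
Q\big|\Psi_n-\varphi_\lambda(k)f(X_n)\big|=O(\delta).
\]
For $f=\eps$ we have $Q|\Psi_n|=O(\delta)$.
\end{proposition}
\begin{proof}
Fix an edge $bw$ with $b$ even, and let $r=(\log(1/\lambda))^{K_0}$. By \eqref{W} there is a disjoint edge $b'w'$, with $b'$ even and within distance $r$, such that $W\le C/r$ between end-points of the two edges. Consider the measure $\omega$ on disjoint rays $R,R',S,S'$ from $b,w,b',w'$. We write $\approx$ when the difference has $L^1(\omega)$-norm at most $Cr^{-c}+O(\delta)$.

The measure $\omega$ describes the event that $bw$ and $b'w'$ lie on distinct open paths, with $bw$ blue and $b'w'$ of either prescribed colour. Apply Lemma~\ref{labels} for each colour, and then Corollary~\ref{several} twice:
\begin{align*}
\Psi_{G-R}(w)&\approx\Psi_{G-S}(w')\approx\Psi_{G-R-R'-S}(w'),\\
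\Psi_{G-R}(w)&\approx\Psi_{G-S'}(b')\approx\Psi_{G-R-R'-S'}(b').
\end{align*}
The right sides are the conditional expectations of $f(\ed S')$ and of $f(\ed S)$ given the other three rays. Add the two lines and take the conditional expectation given $R,R'$. By \eqref{pair} in $G-R-R'$, and Corollary~\ref{several} again,
\[
2\Psi_{G-R}(w)\approx\Psi_{G-R-R'}(b')+\Psi_{G-R-R'}(w')\approx\varphi_\lambda(k)\big(f(b')+f(w')\big).
\]
The last expression is $2\varphi_\lambda(k)f(w)+O(r|k|)$, and it vanishes if $f=\eps$.

It remains to remove $S,S'$. The marginal weight of $\gamma=(R,R')$ is $\omega(R,R')M^2I_{b'}(\gamma)I_{w'}(\gamma)$. For even $y$, \eqref{switch} in $G$ and in $G-y$ gives
\[
\sum_\gamma\lambda^2z(\gamma)z(\gamma,y)=z(b,y)M,\qquad\sum_\gamma\lambda^2z(\gamma,y)^2=z(b,y)z(w,y).
\]
Together with \eqref{HL}, this yields
\[
\sum_\gamma\omega(R,R')\big(1-I_y(\gamma)\big)^2=W(b,y)+W(w,y)-W(b,y)W(w,y)/M^2.
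\]
The same holds for odd $y$ by symmetry. Hence $I_{b'},I_{w'}\ge1/2$ outside a set of weight $C/r$. Our estimate for $\Psi_{G-R}(w)$ therefore holds for the measure $\omega(R,R')$, with an error $Cr^{-c}+O(\delta)$. Summed over the neighbours $b$ of $w$, this measure is $2dM^2Q$ up to translation. As $K_0$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Varying the activity}
Let $\xi_n$ record the first $n$ steps from $o$ along the arrows. The record stops earlier if we return to $o$ or reach a vertex with no outgoing edge. Let $\mathcal A_n$ be the event that it has $n$ steps and does not return to $o$. By \eqref{long},
\begin{equation}\label{An}
\P_\lambda\big(\mathcal A_n\setminus\{o\text{ open}\}\big)\le C\lambda^{-1/2}/n,\qquad\P_\lambda\big(\{o\text{ open}\}\setminus\mathcal A_n\big)\le C\lambda n.
\end{equation}

\begin{lemma}\label{tv}
For $0<\lambda'\le\lambda$, the laws of $\xi_n$ under $\P_\lambda$ and $\P_{\lambda'}$ are at total variation distance at most $C\sqrt{\lambda n}+O(\delta)$, uniformly in $n$ and $\lambda'$. Moreover $M(\lambda)$ converges to a limit $M_0>0$, and $\partial_\theta\log M=O(\delta)$.
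\end{lemma}
\begin{proof}
Give the blue and red matchings activities $e^{\theta_1}$ and $e^{\theta_2}$. The probability of each value of $\xi_n$ is a function of $\theta_1$ times a function of $\theta_2$. Let $U,V$ be the two logarithmic derivatives at $\theta_1=\theta_2=\theta$. The probabilities sum to one, so the mixed derivative gives $\E_\lambda[UV]=0$. Hence $\E_\lambda(U+V)^2=\E_\lambda(U-V)^2$.

In finite volume, $U-V$ is the conditional expectation, given $\xi_n$, of the number of blue monomers minus the number of red monomers. The components not containing $o$ can be reversed, so they do not contribute. If $v'$ and $v$ are the first and last vertices of the open path through $o$, we obtain
\[
U-V=\E_\lambda\big[(\eps(v)-\eps(v'))\mathbf 1_{\{o\text{ open}\}}\,\big|\,\xi_n\big].
\]
For $\eps(v)$, condition further on the whole path up to $n$ steps after $o$. For $\eps(v')$, condition on the whole path after $o$ and reverse it. Proposition~\ref{forget} with $f=\eps$ and \eqref{An} then give $\E_\lambda|U-V|\le C\lambda n+O(\delta)$. Since $|U-V|\le2$, the score $U+V$ has $L^2$-norm at most $C\sqrt{\lambda n}+O(\delta)$. Integrating over $\theta\le\log\lambda$ proves the first claim.

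Take $n=\lceil\lambda^{-3/4}\rceil$ and use \eqref{An}. It follows that $M$ varies by $O(\delta)$ on $[\lambda/e,\lambda]$. These variations are summable, so $M$ converges, and the limit is positive by Proposition~\ref{apriori}. By \eqref{schwarz} with $f=-\eps$, the function $\log M$ has a bounded second derivative in $\theta$. Taylor's formula gives the last claim.
\end{proof}

The next lemma says that raising the activity kills the walk at a constant rate. We obtain it from near equality in the Cram\'er--Rao inequality.

\begin{lemma}\label{score}
The score $\mathcal S(\gamma)=\partial_\theta\log P_\lambda(\gamma)$ satisfies $E(\mathcal S-1+N/\tau)^2=O(\delta)$.
\end{lemma}
\begin{proof}
Under $P$, the path is the component of $o$ in the superposition of matchings of $G-o$ and $G$. As in the previous proof, $\mathcal S=U+V$ with $E[UV]=0$. Here $U-V$ is the centred version of $-(-1)^N$. So $E\mathcal S=0$ and $E\mathcal S^2\le1$. Also, by Lemma~\ref{tv},
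\[
E[\mathcal SN]=\partial_\theta\tau=-\tau(1+O(\delta)).
\]
It therefore suffices to show that $EN^2=2\tau^2(1+O(\lambda^{1/2}))$.

Take disjoint edges $bw$ and $b'w'$, with $b,b'$ even. By \eqref{switch},
\[
z(b,w')z(b',w)-z(b,b')z(w,w')
\]
is the weight of the systems from these four points which contain a connection. Adding the two edges turns these systems bijectively into the open paths and the loops which contain both edges. Now sum over $b'w'$. Inserting \eqref{HL} and using \eqref{W}, the displayed expression sums to
\[
2dM^2\sum_y\big(W(b,y)+W(w,y)\big)+O(\lambda^{-1/2})=2M^2\tau+O(\lambda^{-1/2}).
\]
The loops contribute $O(\lambda^{-1/2})$ by \eqref{long}, and the open paths contribute $M^2Q[N]+O(1)$. Since $EN^2=\tau Q[N]$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
\begin{proof}
The first two assertions follow from Lemma~\ref{tv}. We divide the rest into three steps.

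\emph{Step 1: the end-point.}
By Lemma~\ref{score}, $\partial_\theta\varphi_\lambda(k)=\varphi_\lambda(k)-Q[e^{ik\cdot X_N}]+O(\delta)$. Apply Proposition~\ref{forget}, first to the path and then to its reversal. For $|k|\le\lambda^{1/4}$ this gives
\[
Q[e^{ik\cdot X_N}]=\varphi_\lambda(k)\,Q[e^{ik\cdot X_n}]+O(\delta)=\varphi_\lambda(k)^2+O(\delta).
\]
We arrive at the logistic equation
\begin{equation}\label{logistic}
\partial_\theta\varphi_\lambda(k)=\varphi_\lambda(k)-\varphi_\lambda(k)^2+O(\delta).
\end{equation}

Let $\lambda_j=j^24^{-j}$, and let $\nu_j$ be $j^2$ times the law of $2^{-j}X_N$ under $P_{\lambda_j}$. Define
\[
\Phi_j(k)=j^2\big(1-\varphi_{\lambda_j}(2^{-j}k)\big)=\int(1-\cos k\cdot x)\,d\nu_j(x).
\]
By Proposition~\ref{apriori}, $\int|x|^2d\nu_j\le C$. So the functions $\Phi_j$ are uniformly bounded and uniformly Lipschitz on compact sets. On such sets, put $\tilde\Phi_j=\Phi_j/(1-\Phi_j/j^2)=\Phi_j+O(j^{-2})$. Gr\"onwall's inequality applied to \eqref{logistic} loses only a power of $j$ on the interval $4^{-j}\le\lambda\le\lambda_j$. Hence, on this interval and for every $K$,
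\begin{equation}\label{solved}
\varphi_\lambda(2^{-j}k)=\frac1{1+\tilde\Phi_j(k)4^{-j}/\lambda}+O(j^{-K}).
\end{equation}
Taking $\lambda=\lambda_{j+1}$, we get
\[
\Phi_{j+1}(k)=4\Phi_j(k/2)+O(j^{-2})=\Phi_j(k)+2\int\big(1-\cos(k\cdot x/2)\big)^2d\nu_j(x)+O(j^{-2}).
\]
The sequence $\Phi_j(k)$ is bounded, and it is increasing up to summable errors. It thus converges to a limit $\Phi(k)$, locally uniformly. Moreover the last integral tends to zero for every $k$. By Cauchy--Schwarz,
\[
2\Phi_j(k)+2\Phi_j(k')-\Phi_j(k+k')-\Phi_j(k-k')=2\int(1-\cos k\cdot x)(1-\cos k'\cdot x)\,d\nu_j\longrightarrow0.
\]
So $\Phi$ is continuous and satisfies the parallelogram law, which makes it a quadratic form. Lattice symmetry gives $\Phi(k)=q|k|^2$. Choosing $j$ with $1\le4^j\lambda<4$ in \eqref{solved}, we conclude that
\begin{equation}\label{yukawa}
\varphi_\lambda(\sqrt\lambda\,k)\longrightarrow\frac1{1+q|k|^2}\qquad\text{as }\lambda\downarrow0.
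\end{equation}
We have $P(X_N=y)=\lambda W(o,y)/M$. By Proposition~\ref{apriori} the limit in \eqref{yukawa} is thus at most $C/|k|^2$, so $q>0$. Set $\sigma^2=q/(dM_0)$. Since $|\mathrm{Cov}(m_o,m_y)|=\lambda^2W(o,y)$ for $y\ne o$, this proves \eqref{debye}.

\emph{Step 2: the end-point and the lifetime, given the past.}
Fix $s>0$ and put $\lambda'=(1+s)\lambda$. Here $\tau=\tau(\lambda)$, and $\simeq$ means that the $\ell^1$-distance tends to zero. By Lemma~\ref{score} and the convergence of $M$, the derivative of
\[
u\longmapsto(1+u)^{-1}e^{-(s-u)N/\tau}P_{(1+u)\lambda},\qquad0\le u\le s,
\]
tends to zero in $\ell^1$, uniformly in $u$. Using \eqref{tail} for the second relation, we obtain
\begin{equation}\label{tilt}
P_{\lambda'}\simeq(1+s)e^{-sN/\tau}P_\lambda,\qquad Q_{\lambda'}\simeq(1+s)^2e^{-sN/\tau}Q_\lambda.
\end{equation}

Let $\pi=(X_0,\dots,X_n)$ be the past of the mark, and let $\pi^-$ be $\pi$ without its last vertex. The marginal law of $\pi$ is
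\[
Q_\lambda(\pi)=\frac{z(\pi)z(\pi^-)}{M\tau}=\frac{\sqrt{P_\lambda(\pi)P_\lambda(\pi^-)}}{2dM}.
\]
Each $\pi^-$ has at most $2d$ extensions. So the first relation in \eqref{tilt} and Cauchy--Schwarz give
\begin{equation}\label{past}
Q_{\lambda'}(\pi)\simeq(1+s)e^{-sn/\tau}Q_\lambda(\pi).
\end{equation}
Put $D=\sqrt\lambda(X_N-X_n)$. For functions $F$ of the past with $|F|\le1$, Proposition~\ref{forget} at activity $\lambda'$ and \eqref{yukawa} give, uniformly in $F$,
\[
Q_{\lambda'}[Fe^{ik\cdot D}]=\frac{1+s}{1+s+q|k|^2}\,Q_{\lambda'}[F]+o(1).
\]
Insert \eqref{tilt} on the left and \eqref{past} on the right. As $n/\tau$ is tight, the factor $e^{-sn/\tau}$ can be absorbed into $F$. We find that
\[
Q_\lambda\big[e^{-s(N-n)/\tau+ik\cdot D}\,\big|\,\pi\big]\longrightarrow\frac1{1+s+q|k|^2}\qquad\text{in }L^1.
\]
The limit is the transform of $(\zeta,\sqrt{2q}\,B_\zeta)$, where $\zeta$ is an independent exponential variable of mean one. Thus $((N-n)/\tau,D)$ converges in law to this pair, conditionally on any events of the past whose probabilities stay bounded away from zero.

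\emph{Step 3: fixed times.}
Let $\ell$ be an integer with $\lambda\ell\to t>0$, and put $\bar t=t/(2dM_0)=\lim\ell/\tau$. By Step 2,
\[
Q\big[e^{ik\cdot D};\,N\ge n+\ell\,\big|\,\pi\big]\longrightarrow\frac{e^{-\bar t(1+q|k|^2)}}{1+q|k|^2}\qquad\text{in }L^1.
\]
On the left side, apply Proposition~\ref{forget} with the mark moved to $n+\ell$. By \eqref{yukawa}, the part of the path after that time contributes the factor $1/(1+q|k|^2)$. Therefore
\[
Q\big[e^{i\sqrt\lambda\,k\cdot(X_{n+\ell}-X_n)};\,N\ge n+\ell\,\big|\,\pi\big]\longrightarrow e^{-t/(2dM_0)}\,e^{-\sigma^2|k|^2t/2}\qquad\text{in }L^1.
\]
The same holds after moving the mark, since the resulting measure is dominated by $Q$. Applying this to successive increments, from the last to the first, gives the convergence of finite-dimensional distributions.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
\begin{proof}
Fix $0=t_0<t_1<\dots<t_p$ and $k_1,\dots,k_p\in\R^d$. Put
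\[
F_n=\mathbf 1_{\mathcal A_{\lfloor nt_p\rfloor}}\exp\Big(\frac i{\sqrt n}\sum_{j=1}^pk_j\cdot\big(Y_{\lfloor nt_j\rfloor}-Y_{\lfloor nt_{j-1}\rfloor}\big)\Big).
\]
This is a function of $\xi_{\lfloor nt_p\rfloor}$, and hence a local function. Fix $\eta>0$ and take $\lambda=\eta/n$. In Lemma~\ref{tv} let $\lambda'\downarrow0$ along the sequence which defines $\mu$. This gives
\[
\limsup_{n\to\infty}\big|\E F_n-\E_{\eta/n}F_n\big|\le C\sqrt{\eta t_p}.
\]
By \eqref{An}, loops contribute $o(1)$ to $\E_{\eta/n}F_n$. Theorem~\ref{thm2} therefore yields
\[
\E_{\eta/n}F_n\longrightarrow2dM_0^2\,e^{-\eta t_p/(2dM_0)}\prod_{j=1}^pe^{-\sigma^2|k_j|^2(t_j-t_{j-1})/2}.
\]
Now let $\eta\downarrow0$. Under $\P$ there are no monomers, so the events $\mathcal A_n$ decrease to $\mathcal I$. Taking all $k_j=0$ gives $\P(\mathcal I)=2dM_0^2$. For general $k_j$ we obtain the characteristic function of the increments of $\sigma B$, which proves the theorem.
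\end{proof}

\appendix
\section{Appendix}
We prove Proposition~\ref{apriori}. The following result is our only input on long-range order. We quote the corrected version of \cite{T}. Its constant differs from the one quoted in \cite{QT}, and only positivity is needed here.

\begin{theorem}[{\cite[Theorem 2.1]{T}}]\label{taggi}
Let $\Xi_L(x)$ be the number of dimer covers of $(\Z/L\Z)^d$ with $o$ and $x$ removed, divided by the number of dimer covers of $(\Z/L\Z)^d$. If $d>2$, then $\liminf L^{-d}\sum_x\Xi_L(x)>0$ as $L\to\infty$ through even integers.
\end{theorem}

\begin{proof}[Proof of the bounds on $M$]
The quantity $M^2$ is the probability that a given edge is a blue edge of an open path. So $M\le1$, and the same holds for its analogue $M_L$ on an even torus.

Let $\ell=\lceil\lambda^{-1/d}\rceil$, let $L$ be a large multiple of $2\ell$, and tile the torus by cubes of side $\ell$. Give each cube the activity $0$ or $\lambda$. Cut the torus into two halves along faces of cubes. The partition function is the sum, over the set of dimers crossing the cut, of a product of partition functions of the halves. It is therefore reflection positive, and the chessboard estimate \cite[Theorem 4.1]{FILS} applies. If $Z_s$ denotes the partition function with constant activity $s$, the estimate gives, for any cubes $\Delta,\Delta'$,
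\[
1+\frac{\lambda^2}2\sum_{x\in\Delta,\,y\in\Delta'}\Xi_L(y-x)\le\frac{Z(\text{activity }\lambda\text{ on }\Delta\cup\Delta'\text{ only})}{Z_0}\le\Big(\frac{Z_\lambda}{Z_0}\Big)^{2\ell^d/L^d}.
\]
By Theorem~\ref{taggi}, the sum is at least $c\ell^{2d}$ for some pair of cubes. Also $L^{-d}\log(Z_\lambda/Z_0)=\int_0^\lambda M_L(s)\,ds$. Letting $L\to\infty$, we get $\int_0^\lambda M(s)\,ds\ge c\lambda$.

The monomer density $sM(s)$ is increasing. Hence the integral is at most $\eta\lambda+\lambda M(\lambda)\log(1/\eta)$ for every $\eta\in(0,1)$. Choosing $\eta$ small gives $M(\lambda)\ge c$.
\end{proof}

\begin{proof}[Proof of the other two bounds]
Work on an even torus with cross-section $\Sigma=(\Z/L\Z)^{d-1}$. We first send its length in the direction $e_1$ to infinity, and then let $L\to\infty$. On the space with orthonormal basis indexed by the subsets of $\Sigma$, let $a_x$ remove $x$ from a set, and give zero if $x$ is absent. Let $\mathcal C$ take complements, so that $\mathcal Ca_x\mathcal C=a_x^*$. The transfer matrix is
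\[
T=\text{const}\cdot\exp\Big(\lambda\sum_xa_x+\sum_{\{x,y\}:\,x\sim y}a_xa_y\Big)\,\mathcal C.
\]
It is symmetric and primitive. Normalise it to have top eigenvalue $1$, with unit eigenvector $\Omega$.

Let $O$ be a linear combination, with coefficients in $[-1,1]$, of the operators $a_x$ or of the operators $a_xa_y$ with $x\sim y$. Removing the corresponding vertices in one layer replaces $T$ by $OT$. Since $O$ commutes with the exponential, $OT=TO^*$. Let $\nu$ be the spectral measure of $T$ for the vector $O^*\Omega$, with its atom at $1$ removed. The truncated correlation of two such insertions, $j\ge0$ layers apart, is
\[
\langle\Omega,OT^jOT\Omega\rangle-\langle\Omega,O\Omega\rangle^2=\int t^{j+1}\,d\nu(t).
\]
As $TO^*\Omega=O\Omega$, and operators with disjoint supports commute,
\begin{equation}\label{comm}
\int(1-t^2)\,d\nu(t)=\|O^*\Omega\|^2-\|O\Omega\|^2=\langle\Omega,[O,O^*]\Omega\rangle\le C|\Sigma|.
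\end{equation}
We also have
\begin{equation}\label{kernel}
\sum_{j\in\Z}e^{ik_1j}t^{|j|+1}=\frac{t(1-t^2)}{1-2t\cos k_1+t^2},\qquad1-2t\cos k_1+t^2\ge\sin^2k_1.
\end{equation}

First take $O=\sum_x\cos(k_\perp\cdot x)a_x$, and then its sine analogue. By \eqref{comm} and \eqref{kernel}, the Fourier transform of $z(o,y)-M^2=-\eps(y)W(o,y)$ is at most $C/\sin^2k_1$ in absolute value. The limit $L\to\infty$ is justified by \eqref{tail}. Shifting $k$ by $(\pi,\dots,\pi)$ and permuting the coordinates gives the bound on $W$.

Next take $O=\sum_{x\in\Sigma}\eps(x)a_xa_{x+e_2}$, and consider the total flow
\[
\mathcal J=\sum_x\eps(x)\mathbf 1\{\{x,x+e_2\}\text{ is a dimer}\}.
\]
The sign $\eps$ alternates from one layer to the next, so we use \eqref{kernel} with $k_1=\pi$. The diagonal terms of $\mathcal J^2$ contribute at most $|\Sigma|$ per layer. The variance of $\mathcal J$ per layer is therefore at most
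\[
|\Sigma|+\int\frac{t(1-t)}{1+t}\,d\nu(t)\le|\Sigma|+\int(1-t^2)\,d\nu(t)\le C|\Sigma|.
\]
For two independent matchings, the difference of their flows is the sum of the displacements of the components in the direction $e_2$. The components can be reversed independently. So $2\operatorname{Var}\mathcal J$ is at least the expected sum of the squared displacements of the open paths. Dividing by the volume and using Fatou's lemma gives $\lambda M\,E(X_N\cdot e_2)^2\le C$. Since $M\ge c$, the proof is complete.
\end{proof}

\end{document}
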